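\documentclass[preprint]{elsarticle}
\usepackage{amssymb,url,amsmath,mathtools}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\T{{\mathcal T}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\n{{\mathfrak n}}
\newcommand\mat[4]{\left[\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\right]}
\newproof{pf}{Proof}

\begin{document}

\begin{frontmatter}
\title{Eigenvalues of Lazebnik--Ustimenko Graphs over Noncommutative Rings,
and Expansion in the Groups $E_2(R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be spaces of matrices over $\F_q$ with $A^2=B^2=0$, and let $D(A,B)$ be the
coset graph of the groups $1+A$ and $1+B$. The Lazebnik--Ustimenko graphs arise from particular
one-dimensional $A$ and $B$, and for them Ustimenko's bound $\lambda_2/\lambda_1\leqslant2/\sqrt q$
was recently proved. We show that $\lambda_2/\lambda_1\leqslant2\sqrt q/(q-1)$ for every graph
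$D(A,B)$, whatever the size of the matrices and the dimensions of $A$ and $B$. A similar bound
holds in every finite ring of order prime to~$30$. It follows that the elementary groups $E_2(R)$,
over all such rings $R$ with $m$ generators, commutative or not, form an expander family with
respect to explicit elementary matrices. This carries over to rank one a theorem known for $E_d(R)$
with $d\geqslant3$. The same proof gives property~(T) for $E_2(R)$ when $R$ is a finitely
generated algebraic algebra over $\F_p$, $p\geqslant7$.
\end{abstract}
\end{frontmatter}

\section{Introduction}\label{introduction}

Write $\lambda_1>\lambda_2\geqslant\cdots$ for the adjacency eigenvalues of a finite connected
graph. If the graph is bipartite, with degree $c$ on one side and $d$ on the other, then
$\lambda_1=\sqrt{cd}$. The ratio $\lambda_2/\lambda_1$ measures how well the graph is connected.
Regular graphs of bounded degree form an {\em expander family\/} exactly when this ratio stays below
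a constant smaller than~$1$; see e.g.~\cite{Lub}. A $q$-regular bipartite graph with
$\lambda_2\leqslant2\sqrt{q-1}$ is called {\em Ramanujan\/}.

The $q$-regular bipartite graphs $D(k,q)$ of Lazebnik and Ustimenko~\cite{LU}, and their components
$CD(k,q)$, were introduced as dense graphs of large girth~\cite{LUW}. Ustimenko's conjecture says
that they are also nearly Ramanujan, with $\lambda_2\leqslant2\sqrt q$. Moorhouse, Sun and
Williford~\cite{MSW} proved it for $k=4$ by computing the spectrum, and Gupta and
Taranchuk~\cite{GT} treated $k=5$ for odd~$q$. Yang, Cai, Zhang and Sun~\cite{YCZS} have now
deduced the full conjecture from a theorem of Drinfeld, and they ask what happens over other finite
commutative rings.

Their description of the graphs \cite[Prop.~4.3]{YCZS} identifies $CD(4n-5,q)$ with the coset
graph of the groups $1+\F_qa$ and $1+\F_qb$, where
\[a=\mat0100,\qquad b=\mat00t0\qquad\hbox{over }\F_q[t]/(t^n).\]
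Drinfeld's theorem applies because there is a single variable~$t$. We show that the expansion
depends only on the relations $a^2=b^2=0$, and that it survives with any number of noncommuting
variables.

All our rings are associative with~$1$. Call an additive subgroup $A$ of a ring {\em null\/} if
$aa'=0$ for all $a,a'\in A$. Then $1+A$ is a group of units isomorphic to~$A$. For null subgroups
$A,B$ of a finite ring, let $D(A,B)$ be the coset graph of $1+A$ and $1+B$ in the group they
generate.

\begin{theorem}\label{graphs}
\begin{itemize}
\item[(i)] If $A,B$ are null subspaces of a finite-dimensional $\F_q$-algebra, then $D(A,B)$ has
$\lambda_2/\lambda_1\leqslant2\sqrt q/(q-1)$.
\item[(ii)] Let $A,B$ be null subgroups of a finite ring whose order has least prime factor
$p\geqslant7$. Then $D(A,B)$ has $\lambda_2/\lambda_1\leqslant\min\{0.97,\ 2/\sqrt p+3/p\}$.
\end{itemize}
\end{theorem}
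The bound in (i) exceeds Ustimenko's only by the factor $q/(q-1)$, and up to this factor it is best
possible.

The main application is to elementary groups. Let $E_d(R)$ be the group generated by the elementary
$d\times d$ matrices over~$R$. For fixed $d\geqslant3$ and $m$, the groups $E_d(R)$ over all finite
rings with $m$ generators form an expander family. After work of Shalom~\cite{Sh}, this was proved
for commutative rings by Kassabov and Nikolov~\cite{KN}, for matrix rings over them by
Kassabov~\cite{K1}, and in general by Ershov and Jaikin-Zapirain~\cite{EJ}. The last paper shows
that $E_d(\Z\langle x_1,\ldots,x_m\rangle)$ has Kazhdan's property~(T). For $d=2$ this property
fails already over~$\Z$. Expansion for $SL_2(\Z/N)$ is Selberg's theorem, and for the groups
$SL_2(\F_q)$ Lubotzky~\cite{Lub2} obtained it by combining the theorems of Selberg and Drinfeld.
We know of no earlier result in rank one for general noncommutative rings. Put
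\[x(r)=\mat1r01,\qquad y(r)=\mat10r1.\]

\begin{theorem}\label{E2}
Fix $m\geqslant1$. Let $R$ range over all finite rings of order prime to~$30$, and let
$r_1,\ldots,r_m$ be any elements generating $R$ as a ring with~$1$. Then
\[S=\{x(1),\,y(1)\}\cup\{x(r_i)\}\cup\{x(r_ir_j):i<j\}\]
generates $E_2(R)$, and the Cayley graphs {\rm Cay}$(E_2(R),S\cup S^{-1})$ form an expander family.
\end{theorem}
Our method does not reach the primes $2$, $3$ and $5$, and we leave open whether
Theorem~\ref{E2} holds for them.

The proof has two parts. In Section~\ref{local} we bound the angle between two finite abelian
subgroups by the angles between their cyclic subgroups, with a loss that does not depend on the
ranks. Angle criteria go back to Dymara and Januszkiewicz~\cite{DJ} and were developed
in~\cite{EJ,K2}. Applied to bases of $A$ and $B$, they would need $q$ to grow with the dimensions.
We avoid this by averaging a quadratic operator inequality over all pairs of elements, in the spirit
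of Knabe's criterion for spin chains~\cite{Kn}. Sections~\ref{field}--\ref{rings} then treat one
pair of square-zero elements. Section~\ref{field} is the argument of~\cite{YCZS}, with the modulus
$t^n$ replaced by a general polynomial. Section~\ref{primepower} passes from $\F_p$ to $\Z/p^\nu$
using the characters of an abelian normal subgroup, a device familiar from~\cite{Sh}.
Theorem~\ref{E2} is proved in Section~\ref{elementary}.

\section{The Graphs $D(A,B)$ and Angles between Subgroups}\label{results}

Let $G$ be a group generated by two finite subgroups $H$ and $K$. In a unitary representation
of~$G$, write $P_H$, $P_K$, $P_G$ for the orthogonal projections onto the respective fixed spaces.
Define
\[\varepsilon(H,K)=\sup\|P_HP_K-P_G\|,\]
the supremum being over all unitary representations of~$G$. Equivalently, $\varepsilon(H,K)$ is the
supremum of $|\langle v,w\rangle|$ over vectors of norm at most~$1$, with $v$ fixed by $H$ and $w$
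fixed by~$K$, in representations having no nonzero $G$-fixed vector. It is the cosine of the
{\em angle\/} between $H$ and~$K$. When $H,K$ lie in a larger group, the symbol always refers to
the subgroup they generate.

If $G$ is finite, the {\em coset graph\/} has vertex set $G/H\sqcup G/K$, with one edge joining $gH$
to $gK$ for each $g\in G$. Its edges all have multiplicity $|H\cap K|$, which does not affect
$\lambda_2/\lambda_1$. The following facts are standard.

\begin{lemma}\label{basic}
Let $G=\langle H,K\rangle$ be finite.
\begin{itemize}
\item[(i)] Apart from the simple eigenvalues $\pm\sqrt{|H||K|}$, every eigenvalue of the coset graph
has absolute value at most $\varepsilon(H,K)\sqrt{|H||K|}$.
\item[(ii)] Passing to the images of $H,K$ in a quotient of $G$ does not increase~$\varepsilon$.
\item[(iii)] In a direct product of finite groups,
$\varepsilon\bigl(\prod H_i,\prod K_i\bigr)\leqslant\max_i\varepsilon(H_i,K_i)$.
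\end{itemize}
\end{lemma}

\begin{pf}
In the right regular representation, the normalized indicator functions of the cosets $gH$ form an
orthonormal basis of the $H$-fixed space, and likewise for~$K$. The matrix of inner products between
the two bases is the biadjacency matrix divided by $\sqrt{|H||K|}$. This gives~(i), and (ii) is
clear. For (iii), a nontrivial irreducible representation is a tensor product with a nontrivial
factor, and $P_HP_K$ is the tensor product of the operators $P_{H_i}P_{K_i}$.\qed
\end{pf}

For primes $p\geqslant7$ put
\[\alpha_p=\frac{2p}{p^2-1},\qquad
\theta_p=\frac2{\sqrt p}+\Bigl(1-\frac2{\sqrt p}\Bigr)\alpha_p.\]
Since $1-\theta_p=(1-2/\sqrt p)(1-\alpha_p)$, the numbers $\theta_p$ decrease with~$p$. Also
$\theta_p\leqslant2/\sqrt p+2/p$, and $\theta_7+\frac17=0.96997\ldots$. So by Lemma~\ref{basic}(i),
Theorem~\ref{graphs} follows from the next statement, in which the ring may be infinite.

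\begin{theorem}\label{main}
Let $A,B$ be finite null subgroups of a ring $\mathcal R$. Assume that $ab+ba$ lies in a finite
subring for all $a\in A$ and $b\in B$.
\begin{itemize}
\item[(i)] If $\mathcal R$ is an $\F_q$-algebra and $A,B$ are subspaces, then
$\varepsilon(1+A,1+B)\leqslant2\sqrt q/(q-1)$.
\item[(ii)] If $\mathcal R$ has characteristic $N>1$, and the least prime factor of $N$ is
$p\geqslant7$, then $\varepsilon(1+A,1+B)\leqslant\theta_p+1/p$.
\end{itemize}
\end{theorem}

Call a ring {\em periodic\/} if each of its elements lies in a finite subring containing~$1$.
Examples are finite rings and algebraic algebras over finite fields. The {\em Kazhdan constant\/} of
a group with respect to a finite set $S$ is the infimum of $\max_{s\in S}\|sv-v\|$, over unit
vectors $v$ in unitary representations without nonzero fixed vectors. The group has
{\em property\/}~(T) if this constant is positive for some~$S$.

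\begin{theorem}\label{kazhdan}
There is an absolute constant $c_0>0$ with the following property. Let $R$ be a periodic ring of
characteristic prime to~$30$, generated by $r_1,\ldots,r_m$, where $m\geqslant1$. Then the set $S$
of Theorem~\ref{E2} generates $E_2(R)$, with Kazhdan constant at least $c_0/m$.
\end{theorem}

For finite groups with generating sets of bounded size, a uniform lower bound on the Kazhdan
constants makes the Cayley graphs an expander family \cite[Sec.~4.3]{Lub}. Thus
Theorem~\ref{kazhdan} contains Theorem~\ref{E2}.

\section{Background on Congruence Quotients}\label{background}

We use two deep results. Let $\mathcal O=\F_q[[t^{-1}]]$, and let $\T$ be the $(q+1)$-regular tree
whose vertices are the homothety classes of $\mathcal O$-lattices in $\F_q((t^{-1}))^2$; see
\cite[Ch.~II]{Se}. The group $\Gamma=SL_2(\F_q[t])$ acts on $\T$ and preserves its two colour
classes. For nonconstant $f\in\F_q[t]$, let $\Gamma(f)$ be the kernel of reduction modulo~$f$.
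Regard functions on the vertices of $\Gamma(f)\backslash\T$ as $\Gamma(f)$-invariant functions
on~$\T$. Give the orbit of a vertex $v$ the mass $1/|\Gamma(f)_v|$, where $\Gamma(f)_v$ is the
stabilizer. The total mass is finite.

\begin{theorem}[Drinfeld~\cite{D}; see \cite{Mo} and {\cite[Thm.~4.2]{P}}]\label{drinfeld}
In $L^2(\Gamma(f)\backslash\T)$, the adjacency operator of $\T$ has norm at most $2\sqrt q$ on the
orthogonal complement of the functions that are constant on each colour class.
\end{theorem}

\begin{theorem}[Selberg; see {\cite[Sec.~4.4]{Lub}}]\label{selberg}
There is an absolute constant $\kappa>0$ such that, for every $N>1$, the Kazhdan constant of
$SL_2(\Z/N)$ with respect to $\{x(1),y(1)\}$ is at least~$\kappa$.
\end{theorem}

We also need a well-known fact about two projections.

\begin{lemma}\label{two}
If $P,Q$ are orthogonal projections and $\theta\geqslant0$, then $\|PQ\|\leqslant\theta$ if and only
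if $(1-P)+(1-Q)\geqslant1-\theta$.
\end{lemma}

\begin{pf}
We may assume that $P,Q$ are not both zero. Let $T$ be the map $(u,w)\mapsto u+w$ on the direct sum
of their ranges. Then $TT^*=P+Q$ and $T^*T=1+\mat0{PQ}{QP}0$. The last summand has symmetric
spectrum and norm $\|PQ\|$. Hence $\|P+Q\|=1+\|PQ\|$.\qed
\end{pf}

\section{From Cyclic Subgroups to Abelian Subgroups}\label{local}

\begin{theorem}\label{ltg}
Let $H,K$ be finite abelian subgroups of a group.
\begin{itemize}
\item[(i)] Suppose $H$ and $K$ are vector spaces over $\F_q$, and
$\varepsilon(\F_qh,\F_qk)\leqslant\theta$ for all $h\in H$, $k\in K$. Then
$\varepsilon(H,K)\leqslant q\theta/(q-1)$.
\item[(ii)] Suppose every prime factor of $|H||K|$ is at least~$p$, and
$\varepsilon(\langle h\rangle,\langle k\rangle)\leqslant\theta$ for all $h\in H$, $k\in K$. Then
$\varepsilon(H,K)\leqslant\theta+1/p$.
\end{itemize}
\end{theorem}

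\begin{pf}
In case (i) put $\gamma=1-1/q$, and write $[h]$ for the subspace $\F_qh$. In case (ii) put
$\gamma=1-1/p$ and $[h]=\langle h\rangle$. We may assume $\theta<\gamma$, since otherwise the
claimed bound is at least~$1$. Fix a unitary representation of $G=\langle H,K\rangle$ without
nonzero fixed vectors, and set $X_h=1-P_{[h]}$ and $Y_k=1-P_{[k]}$. We claim that
\begin{equation}\label{pair}
X_hY_k+Y_kX_h\geqslant-\theta(X_h+Y_k)\qquad\hbox{for all }h\in H,\ k\in K.
\end{equation}
Both sides vanish on the vectors fixed by both $[h]$ and $[k]$. On the orthogonal complement of these
vectors, Lemma~\ref{two} gives $X_h+Y_k\geqslant1-\theta$, and so
$(X_h+Y_k)^2\geqslant(1-\theta)(X_h+Y_k)$. Expanding the square gives~\eqref{pair}.

Inequality \eqref{pair} is affine in each of $X_h$ and $Y_k$, and it no longer mentions the group
generated by $[h]$ and $[k]$. We may therefore average it over $h$ and $k$ independently. With
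\[X=\frac1{|H|}\sum_{h\in H}X_h,\qquad Y=\frac1{|K|}\sum_{k\in K}Y_k,\]
we obtain $XY+YX\geqslant-\theta(X+Y)$.

Decompose the space under the abelian group~$H$. On the eigenspace of a character $\chi$, the
operator $X$ is a scalar, namely the proportion of $h\in H$ for which $\chi$ is nontrivial on~$[h]$.
This is $0$ if $\chi$ is trivial. Suppose $\chi$ is nontrivial. In case (ii) the proportion is
$1-1/\mathrm{ord}(\chi)\geqslant\gamma$. In case (i) we have $\chi=\psi\circ\ell$, where $\psi$ is a
nontrivial additive character of $\F_q$ and $\ell$ is a nonzero $\F_q$-linear form. Then $\chi$ is
trivial on $[h]$ exactly when $\ell(h)=0$, so the proportion equals~$\gamma$. In both cases
\[X^2\geqslant\gamma X,\qquad\gamma(1-P_H)\leqslant X\leqslant1-P_H,\]
and in case (i) we have $X=\gamma(1-P_H)$. The same holds for $Y$ and~$K$.

The positive operator $Z=X+Y$ now satisfies $Z^2\geqslant(\gamma-\theta)Z$, so its spectrum misses
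the interval $(0,\gamma-\theta)$. Its kernel consists of the vectors fixed by $H$ and $K$, and is
therefore zero. An isolated point of the spectrum is an eigenvalue, so $Z\geqslant\gamma-\theta$.
Hence $(1-P_H)+(1-P_K)$ is at least $1-\theta/\gamma$ in case (i), and at least $\gamma-\theta$ in
case~(ii). Lemma~\ref{two} finishes the proof.\qed
\end{pf}

\section{The case of one variable over $\F_q$}\label{field}

In this section and the next, $\Lambda$ is $\F_q$ or $\Z/p^\nu$, and $f\in\Lambda[t]$ is monic and
divisible by~$t^2$. Put $L=\Lambda[t]/(f)$, and consider the following subgroups of $SL_2(L)$:
\[H=x(\Lambda),\qquad K=y(\Lambda t),\qquad
I=\bigl\{g:g\equiv\mat1*01\bmod t\bigr\}.\]
Both $H$ and $K$ lie in~$I$.

\begin{lemma}\label{onefield}
If $\Lambda=\F_q$, then $\varepsilon(H,K)\leqslant2/\sqrt q$. If moreover $q\geqslant5$, then
$\langle H,K\rangle=I$.
\end{lemma}

\begin{pf}
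Let $v_0,v_1$ be the adjacent vertices of $\T$ given by the lattices $\mathcal O\oplus\mathcal O$ and
$\mathcal O\oplus t\mathcal O$. Their stabilizers in $\Gamma$ are
\[\Gamma_0=SL_2(\F_q),\qquad
\Gamma_1=\bigl\{\mat a0c{a^{-1}}:a\in\F_q^\times,\ \deg c\leqslant1\bigr\}.\]
The neighbours of $v_0$ are the $q$ vertices $hv_1$ with $h\in H$, together with $\omega v_1$, where
$\omega=\mat01{-1}0$.

Elementary matrices generate $SL_2$ of a finite commutative ring, so $\Gamma/\Gamma(f)=SL_2(L)$.
Since $t^2$ divides $f$, each $\Gamma_i$ meets $\Gamma(f)$ trivially. The image of the orbit
$\Gamma v_i$ in $\Gamma(f)\backslash\T$ is thus a copy of $SL_2(L)/\Gamma_i$ in which every vertex
has mass~$1$. Now $I\cap\Gamma_0=H$ and $I\cap\Gamma_1=K$, so $I/H$ and $I/K$ embed in
$\Gamma(f)\backslash\T$ as the sets $Iv_0$ and $Iv_1$. These lie in different colour classes.

Every matrix in $I\Gamma_1$ has lower right entry nonzero modulo~$t$, so $\omega\notin I\Gamma_1$.
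Hence for $g\in I$ the neighbour $g\omega v_1$ of $gv_0$ is not in $Iv_1$. Let $\phi$ be a function
on $I/K$ with sum zero, extended by zero to $\Gamma(f)\backslash\T$. It is orthogonal to the
functions that are constant on colour classes. Its image under the adjacency operator takes the
value $\sum_{h\in H}\phi(ghK)$ at $gv_0$. Theorem~\ref{drinfeld} gives
\[\sum_{gH\in I/H}\Bigl|\sum_{h\in H}\phi(ghK)\Bigr|^2\leqslant4q\sum_{gK\in I/K}|\phi(gK)|^2.\]
This says that $\|P_HP_K-P_I\|\leqslant2/\sqrt q$ in the regular representation of~$I$. For
$q\geqslant5$ the bound is less than~$1$, so every function on $I$ fixed by $H$ and $K$ is constant.
Then $\langle H,K\rangle=I$ and $\varepsilon(H,K)\leqslant2/\sqrt q$. For $q\leqslant4$ there is
nothing to prove.\qed
\end{pf}

\section{The case of one variable over $\Z/p^\nu$}\label{primepower}

Now let $\Lambda=\Z/p^\nu$ with $p\geqslant7$. Let $\bar L=L/pL$, and let $\bar I$ be the group $I$
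formed over~$\bar L$. Put
\[e_+=\mat0100,\quad e_0=\mat100{-1},\quad e_-=\mat0010,\qquad
\n=\bar Le_+\oplus t\bar Le_0\oplus t\bar Le_-\,.\]
The group $\bar I$ acts on $\n$ by conjugation. Let $I_j$ be the group of elements of $I$ congruent
to $1$ modulo~$p^j$. The ring $L$ is free over $\Lambda$, and $L/tL=\Lambda$. So for
$1\leqslant j<\nu$, the map $1+p^jX\mapsto X\bmod p$ embeds $I_j/I_{j+1}$ in~$\n$, compatibly with
conjugation.

\begin{lemma}\label{generate}
Let $\n_+$ and $\n_-$ be the $\bar I$-invariant $\F_p$-subspaces of $\n$ generated by $e_+$ and
$te_-$ respectively. Then
\begin{equation}\label{spans}
\n=\n_++\F_p\,te_-=\n_-+\F_p\,e_+\,.
\end{equation}
Moreover $I_j/I_{j+1}\cong\n$ for $1\leqslant j<\nu$, and $\langle H,K\rangle=I$.
\end{lemma}

\begin{pf}
We have $x(1)Xx(-1)-x(-1)Xx(1)=2[e_+,X]$, and similarly for $y(\pm t)$. So every invariant subspace
is stable under brackets with $e_+$ and with $te_-$. In particular $te_0=[e_+,te_-]$ lies in both
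$\n_+$ and~$\n_-$. The relations
\[[t^ie_0,e_+]=2t^ie_+,\qquad[t^ie_0,te_-]=-2t^{i+1}e_-,\qquad[e_+,t^{i+1}e_-]=t^{i+1}e_0\]
show by induction that both spaces contain $t^ie_0$, $t^ie_+$ and $t^{i+1}e_-$ for all
$i\geqslant1$. This proves~\eqref{spans}.

By Lemma~\ref{onefield}, the group $G=\langle H,K\rangle$ maps onto~$\bar I$. The image of
$G\cap I_j$ in $\n$ is therefore an invariant subspace. It contains $e_+$ and $te_-$, which are the
images of $x(p^j)$ and $y(p^jt)$. By \eqref{spans} it is all of~$\n$. Thus $G$ covers every factor
of the series $I\geqslant I_1\geqslant\cdots\geqslant I_\nu=1$, and $G=I$.\qed
\end{pf}

\begin{lemma}\label{zeros}
Let $\xi:\n\to\F_p$ be linear, and let $X$ be $e_+$ or $te_-$. If the function
$g\mapsto\xi(gXg^{-1})$ is not constant on $\bar I$, then it vanishes on a proportion at most
$\alpha_p$ of~$\bar I$.
\end{lemma}

\begin{pf}
For $g=\mat abcd$ we have
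\[ge_+g^{-1}=\mat{-ac}{a^2}{-c^2}{ac},\qquad g\,te_-\,g^{-1}=t\mat{bd}{-b^2}{d^2}{-bd}.\]
So the function depends on one column of $g$ only. Write $\bar L=L_0\times\cdots\times L_s$ as a
product of local rings, with $t$ nilpotent in $L_0$ and invertible in the other factors. The group
$\bar I$ splits accordingly. For uniformly random $g$, the components $z_0,\ldots,z_s$ of the column
are independent. The component $z_0$ is uniform on an affine space over $\F_p$, namely
$(1+tL_0)\times tL_0$ or $L_0\times(1+tL_0)$. For $i\geqslant1$, the component $z_i$ is uniform on
the unimodular vectors in $L_i^2$, which make up a proportion at least $1-p^{-2}$ of~$L_i^2$.

Our function has the form $\sum_iQ_i(z_i)$, where each $Q_i$ is a polynomial of degree at most $2$
over~$\F_p$. Some $Q_i$ is nonconstant. By the Schwartz--Zippel lemma it takes any given value on a
proportion at most $2/p$ of the affine space containing~$z_i$. After fixing the other components, we
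see that the sum vanishes with probability at most $(2/p)/(1-p^{-2})=\alpha_p$.\qed
\end{pf}

\begin{lemma}\label{onering}
If $\Lambda=\Z/p^\nu$ with $p\geqslant7$, then $\varepsilon(H,K)\leqslant\theta_p$.
\end{lemma}

\begin{pf}
Let $v$ and $w$ be unit vectors, fixed by $H$ and $K$ respectively, in a nontrivial irreducible
representation of~$I$. Put $\theta=2/\sqrt p$. If $I_1$ acts trivially, then
$|\langle v,w\rangle|\leqslant\theta$ by Lemma~\ref{onefield}. Otherwise let $j\geqslant1$ be the
largest index for which $I_j$ acts nontrivially. Then $\n\cong I_j/I_{j+1}$ acts on the space. By
Clifford's theorem the characters that occur form a single $\bar I$-orbit, which we regard as a set
$\Omega$ of nonzero linear forms $\n\to\F_p$.

Let $\tilde v(\xi)$ be the norm of the component of $v$ in the $\xi$-eigenspace, and define
$\tilde w$ likewise. These are unit vectors in $\ell^2(\Omega)$, fixed by $H$ and $K$ respectively,
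and $|\langle v,w\rangle|\leqslant\langle\tilde v,\tilde w\rangle$. Since $x(p^j)$ fixes $v$ and
$y(p^jt)$ fixes $w$, the functions $\tilde v$ and $\tilde w$ are supported on
\[\Omega_+=\{\xi\in\Omega:\xi(e_+)=0\}\qquad\hbox{and}\qquad
\Omega_-=\{\xi\in\Omega:\xi(te_-)=0\}.\]
In particular both sets are nonempty. If $\Omega_+=\Omega$, then every $\xi\in\Omega$ vanishes on
$\n_+$, and by \eqref{spans} any $\xi\in\Omega_-$ is zero. This is impossible, so
$\Omega_+\neq\Omega$. Similarly $\Omega_-\neq\Omega$. Lemma~\ref{zeros} now gives
$|\Omega_\pm|\leqslant\alpha_p|\Omega|$.

Let $\sigma,\tau$ be the norms of the projections of $\tilde v,\tilde w$ onto the constant functions.
By the Cauchy--Schwarz inequality, $\sigma^2\leqslant\alpha_p$ and $\tau^2\leqslant\alpha_p$. The
orthogonal complement of the constants has no nonzero $\bar I$-fixed vector. Lemma~\ref{onefield}
therefore yields
\[\langle\tilde v,\tilde w\rangle\leqslant\sigma\tau+\theta\sqrt{(1-\sigma^2)(1-\tau^2)}
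\leqslant\sigma\tau+\theta(1-\sigma\tau)\leqslant\theta+(1-\theta)\alpha_p=\theta_p,\]
as required.\qed
\end{pf}

\section{Null Subgroups of Arbitrary Rings}\label{rings}

The pairs $(H,K)$ of the last two sections account for all pairs of square-zero elements. The reason
is the classical realization of the algebra with two square-zero generators by $2\times2$ matrices.

\begin{lemma}\label{universal}
Let $a,b$ be elements of a $\Lambda$-algebra $\mathcal R$ with $a^2=b^2=0$, and suppose that
$z=ab+ba$ lies in a finite subring. Then for a suitable $f$ there is a homomorphism from
$\langle H,K\rangle$ to the unit group of $\mathcal R$ which maps $H$ onto $1+\Lambda a$ and $K$
onto $1+\Lambda b$.
\end{lemma}

\begin{pf}
The element $z$ commutes with $a$ and~$b$. Two of its powers coincide, so $f_0(z)=0$ for some monic
$f_0\in\Lambda[t]$. Take $f=t^2f_0$.

In $M_2(\Lambda[t])$, the matrices $a_0=\mat0100$ and $b_0=\mat00t0$ satisfy
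\[a_0^2=b_0^2=0,\qquad a_0b_0+b_0a_0=t.\]
The $\Lambda$-algebra $\mathcal E$ that they generate is a free $\Lambda[t]$-module with basis
$1,a_0,b_0,a_0b_0$, and these relations determine its multiplication. So there is a homomorphism
$\mathcal E\to\mathcal R$ sending $a_0,b_0,t$ to $a,b,z$. It kills $f_0\mathcal E$. Since
$\mathcal E$ contains $tM_2(\Lambda[t])$, it kills $fM_2(\Lambda[t])$ as well. Its restriction to the
group generated by $1+\Lambda a_0$ and $1+\Lambda b_0$ therefore factors through reduction
modulo~$f$.\qed
\end{pf}

\noindent{\sc Proof of Theorem~\ref{main}.}
Let $a\in A$ and $b\in B$. In case (i), Lemmas~\ref{universal}, \ref{onefield} and \ref{basic}(ii)
give $\varepsilon(1+\F_qa,1+\F_qb)\leqslant2/\sqrt q$. Now apply Theorem~\ref{ltg}(i).

In case (ii), the ring $\mathcal R$ is a direct product of algebras over $\Z/\ell^\nu$, one for each
prime power $\ell^\nu$ exactly dividing~$N$. By the Chinese Remainder Theorem, the cyclic groups
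$\langle1+a\rangle=1+\Z a$ and $\langle1+b\rangle=1+\Z b$ are the direct products of their images in
these factors. In the factor belonging to $\ell$, Lemmas~\ref{universal} and~\ref{onering} give
$\varepsilon\leqslant\theta_\ell\leqslant\theta_p$. Hence
$\varepsilon(\langle1+a\rangle,\langle1+b\rangle)\leqslant\theta_p$ by Lemma~\ref{basic}(iii). Now
apply Theorem~\ref{ltg}(ii).\qed

\section{The Groups $E_2(R)$}\label{elementary}

Let $R$ be a nonzero ring as in Theorem~\ref{kazhdan}, and let $N$ be its characteristic. Put
\[\Sigma=\{1\}\cup\{r_i\}\cup\{r_ir_j:i<j\},\]
so that $S=\{y(1)\}\cup x(\Sigma)$ and $|\Sigma|\leqslant2m^2$. Let $M$ be the additive group
generated by~$\Sigma$, which is finite. The element $\omega=x(1)y(-1)x(1)$ satisfies
$\omega x(r)\omega^{-1}=y(-r)$.

\begin{lemma}\label{jordan}
The set $S$ generates $E_2(R)$.
\end{lemma}

\begin{pf}
Let $J$ be the set of $r\in R$ with $x(r)\in\langle S\rangle$, or equivalently with
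$y(r)\in\langle S\rangle$. It is an additive group containing~$\Sigma$, and we must show that $J=R$.

First we show that $r\in J$ implies $r^2\in J$. It suffices to prove
$y(r^2)\in\langle x(1),y(r)\rangle$. This group is the direct product of its images in the factors of
$R$ of prime power characteristic, so we may assume $N=p^\nu$. Choose a monic $f$ divisible by $t^2$
with $f(r)=0$. By Lemma~\ref{generate}, the element $y(t^2)\in I$ is a word in $x(1)$ and $y(t)$.
Substituting $r$ for $t$ proves the claim.

Consequently $J$ is closed under the product $r\circ r'=rr'+r'r$. It therefore contains all monomials
of length at most $2$ in $r_1,\ldots,r_m$. A longer monomial can be written as $uvw$ with $u,v,w$
nonempty, and
\[2uvw=u\circ(vw)-v\circ(wu)+w\circ(uv).\]
Since $N$ is odd, induction on the length shows that $J$ contains every monomial.\qed
\end{pf}

\noindent{\sc Proof of Theorem~\ref{kazhdan}.}
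Take a unitary representation of $E_2(R)$ without nonzero fixed vectors. Let $v$ be a unit vector
that each element of $S$ moves by at most~$\delta$. By Theorem~\ref{selberg}, the vector $v$ is
within $\delta/\kappa$ of a vector fixed by the subgroup $SL_2(\Z/N)$. So every element of that
subgroup moves $v$ by at most $2\delta/\kappa$.

Let $c\in\Z/N$. Every prime $p\mid N$ has $p-1>4$, so there is a unit $\mu\in\Z/N$ for which
$c^2-\mu^4$ is also a unit. Then $u_\pm=(c/\mu\pm\mu)/2$ are units, and $c=u_+^2-u_-^2$. With
$d_\pm=\mathrm{diag}(u_\pm,u_\pm^{-1})$ we have
\[x(cs)=d_+x(s)d_+^{-1}\cdot d_-x(s)^{-1}d_-^{-1}\qquad(s\in\Sigma).\]
Hence $x(cs)$ and its conjugate $y(-cs)$ each move $v$ by at most $C\delta$, where $C=2+12/\kappa$.
Averaging over $c$ gives $\|v-P_{x(\Z s)}v\|\leqslant C\delta$, and likewise for $y(\Z s)$.

The projections $P_{x(\Z s)}$ commute and their product is $P_{x(M)}$. Therefore
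$1-P_{x(M)}\leqslant\sum_{s\in\Sigma}(1-P_{x(\Z s)})$, and the same holds for~$y$. Thus
\[\bigl\langle(2-P_{x(M)}-P_{y(M)})v,v\bigr\rangle\leqslant2|\Sigma|C^2\delta^2
\leqslant4m^2C^2\delta^2.\]

On the other hand $x(M)=1+A$ and $y(M)=1+B$, where $A=\mat0M00$ and $B=\mat00M0$ are finite null
subgroups of $M_2(R)$. For $a\in A$ and $b\in B$, the element $ab+ba$ is diagonal. It lies in a finite
subring because $R$ is periodic. The groups $x(M)$ and $y(M)$ generate $E_2(R)$ by
Lemma~\ref{jordan}. Theorem~\ref{main}(ii) and Lemma~\ref{two} now show that the left side of the
last display is at least $0.03$. So $\delta\geqslant\sqrt{0.03}/(2Cm)$.\qed

\medskip
We close with some examples. Let $q$ be a power of a prime $p\geqslant7$, and let $r_1,r_2$ be
{\em any\/} two matrices generating the ring $M_n(\F_q)$. Then the five block matrices
$x(1)$, $y(1)$, $x(r_1)$, $x(r_2)$, $x(r_1r_2)$ generate $SL_{2n}(\F_q)$, with a Kazhdan constant
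bounded below independently of $n$, $q$, $r_1$ and~$r_2$. For an infinite example, adjoin $1$ to one
of Golod's finitely generated infinite-dimensional nil algebras over~$\F_7$~\cite{G}. The resulting
ring $R$ is periodic, so $E_2(R)$ is an infinite group with property~(T).

As for the sharpness of Theorem~\ref{graphs}(i), the spectrum found in \cite{MSW} shows that
$2\sqrt q$ is an eigenvalue of the connected graph $D(4,q)$ for even $q\geqslant8$. It is then an
eigenvalue of the covering graph $CD(7,q)$, which has the form $D(A,B)$. So the bound cannot be
lowered below $2/\sqrt q$ in general. We do not know whether the factor $q/(q-1)$ is needed. Some
restriction on $q$ is necessary for a uniform gap, since for $q=2$ the graphs $D(A,B)$ include
arbitrarily long cycles.

\end{document}
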